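\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\bl}{{\boldsymbol\lambda}}
\newcommand{\ih}{{\tfrac i2}}
\newcommand{\iq}{{\tfrac i4}}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Spectrum of critical RSOS chains]
{Critical RSOS chains, one-dimensional sums\\
and the spectrum of coset conformal field theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the low-lying spectrum of the critical RSOS chain of type
$A^{(1)}_1$ with level $\ell$ and fusion degree $s$ converges, with all
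multiplicities, to that of the coset conformal field theory
$su(2)_s\times su(2)_{\ell-s}/su(2)_\ell$, for all $1\le s<\ell$.
This includes the unitary minimal series ($s=1$) and the superconformal
minimal series ($s=2$). The eigenstates are labeled by restricted crystal
paths, and their scaled energies are the corner transfer matrix energies of
the paths. As a consequence, the partition function on a rectangular torus
converges to the sum of the squares of the branching functions. The proof
assumes neither the string hypothesis nor any pattern of zeros.
\end{abstract}

\maketitle

\section{Background and main results}

\subsection{Paths and one-dimensional sums}

A Fermionic formula equates two countings. One side sums over crystal paths,
graded by the corner transfer matrix energy. The other counts Bethe states
according to the string hypothesis. Kuniba, Lyu and Okado \cite{KLO} found a
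thermodynamic form of this correspondence: the stationary local energy of a
crystal solves a thermodynamic Bethe ansatz (TBA) equation without spectral
parameter. They closed by asking what happens if the grading is kept, and if
the spectral parameter is restored. Both questions lead to an old expectation,
that the graded sum over paths is the actual spectrum of a critical quantum
chain. We prove this for the restricted solid-on-solid (RSOS) models of type
$A_1^{(1)}$.

Fix integers $1\le s<\ell$ and set $N=\ell+2$. A triple $(a,m,b)$ of integers
in $[0,\ell]$ is \emph{admissible} if $a+m+b$ is even and
$|a-b|\le m\le\min(a+b,2\ell-a-b)$. A \emph{path} is a sequence
$\bl=(\lambda_0,\dots,\lambda_L)$ with every $(\lambda_{j-1},s,\lambda_j)$
admissible. Its local energies are
\[
H_j=\tfrac14|\lambda_{j+1}-\lambda_{j-1}|\in\tfrac12\Z\qquad(0<j<L).
\]
The $j$-th step corresponds to the element of the crystal $B^{(1)}_s$ with
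$x_j=(s+\lambda_{j-1}-\lambda_j)/2$ letters $2$. The local energy of
\cite{KLO} is then $\min(x_{j+1},s-x_j)=\frac12(s+x_{j+1}-x_j)-H_j$.

A path with all $H_j=0$ is a \emph{zigzag}. It alternates between $r+k$ and
$r+s-k$, where $0\le k\le s$ and $0\le r\le\ell-s$. We call $(k,r)$ its
\emph{type}, and identify the types $(k,r)$ and $(s-k,r)$. Put
$g_n(a)=\frac{a(a-n)}{4(n+2)}$. For a path whose middle step has type $(k,r)$,
define
\begin{equation}\label{D}
\begin{split}
D^+(\bl)&=g_s(k)+g_{\ell-s}(r)-g_\ell(\lambda_L)+\sum_{j>L/2}(L-j)H_j,\\
D^-(\bl)&=g_s(k)+g_{\ell-s}(r)-g_\ell(\lambda_0)+\sum_{j\le L/2}jH_j .
\end{split}
\end{equation}

Let $b^\mu_{k,r}(w)=\mathrm{Tr}\,w^{L_0-c/24}$ be the branching function of the
level $\ell$ module of $A_1^{(1)}$ with highest weight $\mu$ in the tensor
product of the modules of levels $s,\ell-s$ with highest weights $k,r$
\cite{GKO}. Here
\[
c=\frac{3s}{s+2}+\frac{3(\ell-s)}{\ell-s+2}-\frac{3\ell}{\ell+2}.
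\]
The evaluation of one-dimensional sums in \cite{ABF,DJKMO} gives
\begin{equation}\label{1d}
\lim_{L\to\infty,\ L\ \mathrm{even}}\ \sum_{\lambda_0=\lambda,\ \lambda_L=\mu}
w^{D^+-c/24}\,\bar w^{D^--c/24}
=\sum_{k=0}^s\sum_{r=0}^{\ell-s}b^\mu_{k,r}(w)\,b^\lambda_{k,r}(\bar w).
\end{equation}
For odd $L$, replace $k$ by $s-k$ in one factor. So $D^\pm$ run over the
eigenvalues of $L_0,\bar L_0$ in the coset theory. In particular $D^\pm\ge0$.

\subsection{Critical RSOS chains}

The periodic RSOS chain acts on the space spanned by the closed paths. Its
Hamiltonian is
\begin{equation}\label{ham}
\mathbf H=\frac{2\pi}N\sum_{j=1}^L\sum_J
\Bigl(\sum_{y=1}^{J/2}\cot\frac{\pi y}N\Bigr)P_J^{(j,j+1)}-Le_\infty ,
\end{equation}
where $P_J^{(j,j+1)}$ projects two neighboring steps onto the fusion channel
$J$, and $e_\infty$ is a constant fixed in Section \ref{ss:T}. For $s=1$ this
is the Temperley--Lieb chain of the Andrews--Baxter--Forrester model. It
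commutes with transfer matrices $t_m(u)$. We treat all the twisted sectors
$\HH^{\lambda\mu}$, whose dimensions count the paths from $\lambda$ to $\mu$.
The periodic chain is $\bigoplus_\lambda\HH^{\lambda\lambda}$.

Huse \cite{Hu} identified the critical points for $s=1$ with the unitary
minimal models. The sums \eqref{1d}, which arise off criticality, suggested the
coset theory for general $s$ \cite{DJKMO}. Bazhanov and Reshetikhin \cite{BR}
derived $c$ from the string hypothesis. Kl\"umper and Pearce \cite{KP} derived
the conformal weights from assumed analytic properties of the eigenvalues.
Whole characters were obtained in \cite{KM,OPW,FP} from patterns of zeros
observed numerically, and they came out as Fermionic sums; see also
\cite{Be,Sc}.

On the rigorous side, the free Fermion case $\ell=2$ is understood; see
\cite{ZW} and the conjectures there and in \cite{KS}. For the related
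six-vertex model there are results on certain states with real Bethe roots
\cite{Ko,DKKMT} and on the free energy at high temperature \cite{GGKS}. We know
of no earlier proof that accounts for all the low-lying RSOS states for general
$(s,\ell)$. For $s\ge2$ even the ground state has complex Bethe roots.

\subsection{Main result}

\begin{theorem}\label{main}
The joint eigenvalues of the transfer matrices on $\HH^{\lambda\mu}$, counted
with multiplicity, can be labeled by the paths from $\lambda$ to $\mu$ so that
the following holds. Let $E(\bl)$ be the eigenvalue of $\mathbf H$, and take
any sequence of paths with $L\to\infty$.
\begin{enumerate}
\item[(i)] $LE(\bl)$ is bounded above if and only if $D^+(\bl)+D^-(\bl)$ is
bounded.
\item[(ii)] In that case
\[
E(\bl)=\frac{2\pi^2}L\Bigl(D^+(\bl)+D^-(\bl)-\frac c{12}+o(1)\Bigr),
\]
and, uniformly on compact subsets of $|\im u|\le\frac12$,
\[
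t_s(u)=\pm\exp\Bigl(-\frac{2\pi}L\Bigl[\bigl(D^+-\tfrac c{24}\bigr)e^{\pi u}
+\bigl(D^--\tfrac c{24}\bigr)e^{-\pi u}+o(1)\Bigr]\Bigr).
\]
\end{enumerate}
\end{theorem}

Up to a constant phase, $t_s(\ih)$ is the translation operator. Hence the
scaled energies and momenta converge to those of the coset theory, with the
generating function \eqref{1d}. No conformal state is missing, and there is no
other state with energy $O(1/L)$.

The isotropic two-dimensional model corresponds to $u=0$. Its partition
function on the $L\times M$ torus, divided by the bulk factor, is
$\mathcal Z_{L,M}=\mathrm{Tr}\,t_s(0)^M$.

\begin{corollary}\label{torus}
Let $L,M\to\infty$ through even integers, with $e^{-2\pi M/L}\to w\in(0,1)$.
Then $\mathcal Z_{L,M}\to\sum_{\lambda,k,r}b^\lambda_{k,r}(w)^2$.
\end{corollary}

\subsection{Outline of the paper}

We give each site its own spectral parameter and pull the sites out of the
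chain one at a time. Section \ref{sec:T} recalls the transfer matrices and
derives a conservation law from the T-system. Section \ref{sec:path} proves
that the inhomogeneous spectrum is simple. This labels the eigenstates by paths
and expresses the momentum of a removed site by local energies. Section
\ref{sec:tba} shows that a site leaving to the right does not change the energy
of the left movers. Momentum conservation then gives the change for the right
movers. Section \ref{sec:proof} completes the proof, Section \ref{sec:ex} gives
an example, and Section \ref{sec:dis} contains a discussion.

Positive constants $C,c_0$ depend only on $\ell$. We write $f^\pm(u)=f(u\pm\ih)$.
``The strip'' is $|\im u|\le\frac12$, and a function is \emph{real} if it is
real on $\R$.

\section{RSOS transfer matrices}\label{sec:T}

\subsection{$R$ matrices}

We work in the unitary modular category of $U_q(sl_2)$ at $q=e^{i\pi/N}$
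\cite{Tu}. Its simple objects $0,\dots,\ell$ are called spins. The twist of $a$
is $e^{2\pi ih_a}$ with $h_a=\frac{a(a+2)}{4N}$, and $B_{mk}$ is the braiding.
We abbreviate $g(a)=g_\ell(a)=h_a-\frac a4$. A loop of spin $m$ around a strand
$a$ has the value
\[
\chi_m(a)=\frac{\sin\bigl(\pi(m+1)(a+1)/N\bigr)}{\sin\bigl(\pi(a+1)/N\bigr)},
\qquad Q_m=\chi_m(0).
\]
Put $\sh u=\sinh(\pi u/N)$ and $K(x)=1/(2\cosh\pi x)$. For spins $m,k$ let $y$
run from $\frac{|m-k|}2+1$ to $\frac{m+k}2$ in steps of $1$, and set
\[
f_{mk}(u)=\prod_y\sh(u+iy)\sh(u-iy),\qquad\kappa_{mk}=\exp(K*\log f_{mk}).
\]
The function $\kappa_{mk}$ is meromorphic, has no zero or pole in
$|\im u|<\frac32$, and satisfies $\kappa_{mk}^+\kappa_{mk}^-=f_{mk}$. The $R$
matrix $m\otimes k\to k\otimes m$ is
\begin{equation}\label{R}
\check R_{mk}(u)=\frac{B_{mk}}{\kappa_{mk}(u)}\sum_J\zeta_J
\prod_{y\le J/2}\sh(u-\ih+iy)\prod_{y>J/2}\sh(u-\ih-iy)\,P_J ,
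\end{equation}
with the phases $\zeta_J$ chosen so that $\check R_{mk}(+\infty)=B_{mk}$. It is
unitary on $\im u=\frac12$. As $\theta$ runs over $\R$, the phase of
$\sh(\theta\pm iy)$ increases by $\pm2\pi(\frac yN-\frac12)$, and that of
$\kappa_{mk}(\theta+\ih)$ by $\pi\min(m,k)/N$. So the phase of
$\check R_{mk}(\theta+\ih)$ in the channel $J$ increases by $2\pi W_J$, where
\begin{equation}\label{W}
W_J=g(J)-g(m)-g(k)-\tfrac14(J-|m-k|).
\end{equation}
It follows that $\check R_{mk}(-\infty)=(-1)^{\min(m,k)}B_{km}^{-1}$ and
$\check R_{mm}(\ih)=i^m$. The limits at $\pm\infty$ are approached
exponentially fast.

\subsection{Transfer matrices and T-system}\label{ss:T}

Take $L$ sites with spins $s_j$ and parameters $\theta_j$. Put
$V=\lambda\otimes s_1\otimes\dots\otimes s_L$ and
$\HH^{\lambda\mu}=\mathrm{Hom}(\mu,V)$. With $\mathrm{tr}_m$ the partial quantum
trace, define
\begin{equation}\label{t}
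t_m(u)=\mathrm{tr}_m\bigl(B_{Vm}\,\check R_{ms_L}(u-\theta_L)\cdots
\check R_{ms_1}(u-\theta_1)\,B_{m\lambda}\bigr).
\end{equation}
Then $t_0=1$ and $t_\ell=(-1)^\mu$. For the homogeneous chain
($s_j=s$, $\theta_j=0$) we set $\mathbf H=i\,t_s'(\ih)\,t_s(\ih)^{-1}$, which
fixes $e_\infty$ in \eqref{ham}. The periodic RSOS chain and
$\bigoplus_\lambda\HH^{\lambda\lambda}$ are two descriptions of the state space
of a torus with $L$ marked points \cite{Tu}. One cuts the torus across the
auxiliary loop of \eqref{t}, and the other cuts it parallel to the loop.

We use the following standard consequences of the Yang--Baxter, inversion,
crossing and fusion relations \cite{DJKMO,BR,KP}. They are local identities in
the Temperley--Lieb category, so they hold in every sector; see \cite{MPR}.

\begin{enumerate}
\item[(T1)] The $t_m(u)$ commute. For real $\theta_j$ one has
$t_m(u)^\dagger=t_m(\bar u)$, and the spectrum does not depend on the order of
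the sites.

\item[(T2)] Suppose that there are $M$ sites of spin $1$, with parameters
$\xi_j$. Put $T_0(u)=\prod_j\sh(u-\xi_j)$, $T_{-1}=T_{\ell+1}=0$, and
$T_m(u)=t_m(u)\prod_j\kappa_{m1}(u-\xi_j)$ for $1\le m\le\ell$. These are forms
of degree $M$ in $e^{\pm\pi u/N}$. The quantities
$A_{jk}=T_{k-j-1}(u+\frac i2(j+k))$, $0\le k-j\le N$, satisfy
\begin{equation}\label{hier}
A_{k-1,k}A_{j,k+1}=A_{k-1,k+1}A_{jk}-A_{k,k+1}A_{j,k-1}.
\end{equation}

\item[(T3)] A site of spin $k$ at $\theta$ is an invariant subspace of $k$
sites of spin $1$, whose parameters form a string with center $\theta$ and
spacing $i$. Its factor in $T_m/t_m$ is $\kappa_{mk}(u-\theta)$ times the
product of $\sh(u-\xi)$ over such a string of length $\max(k-m,0)$.

\item[(T4)] Let two neighboring sites of equal spin have parameters $\pm\ih$,
in the appropriate order. The subspace on which they fuse to $0$ is invariant,
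and $t_m$ acts on it as if the two sites were absent.
\end{enumerate}

From now on $t_m$ and $T_m$ also denote joint eigenvalues. By \eqref{hier},
$A_{jk}=\det(\psi_j,\psi_k)$ for a vector solution $\psi_k$ of a second order
recursion. So the $A_{jk}$ satisfy the Pl\"ucker relations. With (T3), one of
these becomes the T-system
\begin{equation}\label{Tsys}
t_m^+t_m^-=1+y_m,\qquad y_m=S_mt_{m-1}t_{m+1},\qquad
S_m(u)=\prod_{j:\,s_j=m}\tanh\frac{\pi(u-\theta_j)}2
\end{equation}
for $0<m<\ell$. We set $y_0=y_\ell=0$.

Since $S_m^+S_m^-=1$, we have $y_m^+y_m^-=(1+y_{m-1})(1+y_{m+1})$. Insert
$y_m^\pm=t_m(u)t_m(u\pm i)-1$ and cancel a factor $t_m(u)$. This gives
\begin{equation}\label{poly}
t_m(u+i)=t_m(u-i)\,y_m(u+\ih)-\bigl(U+U'+t_mUU'\bigr)(u),
\end{equation}
where $U=S_{m-1}t_{m-2}$, $U'=S_{m+1}t_{m+2}$ and $t_{-1}=t_{\ell+1}=0$. The
cancellation is legitimate even if $t_m\equiv0$, because by \eqref{hier} it can
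be done with the values of $T_1$ as indeterminates.

Let the $\theta_j$ be real. On $\im u=\frac12$ the operator \eqref{t} is a
partial trace of a unitary. By (T1) and the maximum principle,
\begin{equation}\label{bound}
|t_m(u)|\le Q_m\quad\text{in the strip},
\end{equation}
for every eigenvalue and every $L$. Also $y_{s_j}(\theta_j)=0$, so we can
define real \emph{momenta} $p_j$ by
\begin{equation}\label{mom}
t_{s_j}(\theta_j+\ih)=e^{2\pi ip_j}.
\end{equation}
As $\check R_{mm}(\ih)$ is a scalar, the operator on the left is a product of
constant unitaries and of the $\check R_{s_js_k}(\theta_j-\theta_k+\ih)$,
$k\ne j$. For a single site of spin $m$ it equals
$i^me^{2\pi i(h_\mu-h_\lambda)}$.

\subsection{A conservation law}

Let the real parameters $\theta_j$ and an eigenvalue depend analytically on a
real variable $\tau$. With a dot for $\partial_\tau$ and a prime for
$\partial_u$, put $\{a,b\}=(\dot ab'-a'\dot b)/(ab)$.

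Consider the graph formed by the chain of vertices $0,\dots,\ell$, with
$f_m=t_m$, and by one more vertex for each site with $0<s_j<\ell$. That vertex
is joined to $s_j$ and carries $f=\tanh\frac{\pi(u-\theta_j)}2$. Put
$F_v=f_v^+f_v^-$. Then $F_v=1+\prod_{v'\sim v}f_{v'}$ at the \emph{inner}
vertices $1,\dots,\ell-1$, and $F_v=1$ at the others.

If some $t_m$ vanishes for all $u$ and $\tau$, we delete its vertex. In that
case $t_{m\pm1}$ are constants $\pm1$: by \eqref{Tsys} they are bounded away
from $0$ in the strip and have modulus $1$ on its boundary. Define
\[
\Omega(u)=\sum_{(v,v'):\,v\sim v'}\{f_v(u-\iq),f_{v'}(u+\iq)\},
\]
a sum over ordered pairs. This is a version of the two-form of a cluster
algebra \cite{GSV}. Its periodicity is the identity that underlies the
dilogarithm relations of \cite{FS}.

\begin{lemma}\label{omega}
The sum $\sum_jp_j$ does not depend on $\tau$. If $x<\min\theta_j$ or
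$x>\max\theta_j$, then $\int_{x-i/4}^{x+i/4}\Omega\,du=0$.
\end{lemma}

\begin{proof}
We have $\Omega(u+\iq)-\Omega(u-\iq)=\sum_v\{\prod_{v'\sim v}f_{v'},F_v\}=0$.
Consider the period strip $-\frac18\le\im u\le\frac38$. For an inner vertex
$v$, put $a=f_v(u\mp\iq)$ and $b=f_v(u\pm\frac{3i}4)$. The terms containing $a$
add up to
\[
\pm\{a,ab-1\}=\pm\frac{\dot ab'-a'\dot b}{ab-1}.
\]
This is regular where $a=0$, and the other functions in these terms are nonzero
there. The same grouping shows that $\Omega\to0$ as $\re u\to\pm\infty$, since
each $f_v$ has a limit, $f_v'\to0$, and $\dot f_v$ is bounded.

So the only poles come from the site vertices. They lie at $\theta_j+\iq$ and
have residues $-\frac d{d\tau}\log t_{s_j}(\theta_j+\ih)=-2\pi i\dot p_j$. Both
claims follow from the residue theorem.
\end{proof}

\section{Paths as labels of eigenstates}\label{sec:path}

\subsection{Simplicity of the spectrum}

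\begin{proposition}\label{simple}
Let the $\theta_j$ be real, and distinct for sites whose spins have the same
parity. Then the joint spectrum on $\HH^{\lambda\mu}$ is simple.
\end{proposition}

The idea of comparing the commuting family with the functions on a smooth
variety is taken from \cite{MTV}.

\begin{proof}
The operators are normal. By (T3) it suffices to show that the joint
eigenspaces of the associated chain of $M$ sites of spin $1$ are
one-dimensional. Its parameters $\xi^0_j$ are distinct modulo $iN$, and they
contain no full coset of $i\Z/iN\Z$.

Take $\xi$ in a small neighborhood $\mathcal B\subset\C^M$ of $\xi^0$ and a
joint eigenvalue. From $t_\ell=(-1)^\mu$ and $\kappa_{\ell1}=\cosh(\pi u/N)$ we
get $A_{j+1,j+N}=\zeta A_{j,j+1}$ with a fixed fourth root of unity $\zeta$.
Also $A_{j,j+N}=0$. Hence $\psi_{j+N}=-\zeta\psi_j$.

Thus $A=(A_{jk})_{0\le j<k<N}$ is a decomposable bivector whose entries are
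binary forms of degree $M$. They have no common zero, since they include all
$N$ shifts of $T_0$. The space of all such bivectors is a $\C^*$-bundle over
the space of degree $M$ maps $\mathbb P^1\to\mathrm{Gr}(2,N)$. It is smooth,
because the tangent bundle of the Grassmannian is globally generated
\cite{FuP}. Our $A$ also satisfies $A_{jk}(u+i)=A_{j+1,k+1}(u)$, with
$A_{jN}=\zeta A_{0j}$. This says that $A$ is fixed by a linear automorphism of
finite order, and the fixed locus is again smooth.

Near $\xi^0$, the roots $\xi$ and a scale factor are local coordinates for
$T_0$. So the pairs $(\xi,A)$ with $A$ in the fixed locus and
$T_0=\prod_j\sh(u-\xi_j)$ form a complex manifold $\mathcal X$ over
$\mathcal B$. Its fibers are finite. Indeed, given $T_0$, the form $T_1$
determines $A$, and $A_{0N}=0$ reads
\[
\prod_{k=1}^{N-1}T_1(u+ik)+(\text{terms of lower degree in }T_1)=0 .
\]
So each fiber is a bounded affine algebraic set. Hence $\dim\mathcal X\le M$.

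For real, widely separated $\xi_j$ the spectrum is simple. In fact, for $u$
between $\xi_j$ and $\xi_{j+1}$ the operator $\pm t_1(u)$ tends to the loop
around $\lambda$ and the first $j$ sites. This loop acts on the path basis by
$\chi_1(\lambda_j)$, and these numbers separate the paths. So the spectrum is
simple for generic $\xi$. Therefore a function that vanishes on $\mathcal X$
acts by zero, and $\HH^{\lambda\mu}\otimes\mathcal O_{\mathcal B}$ is a
coherent sheaf on $\mathcal X$.

This sheaf is free over $\mathcal B$, so its nonzero stalks have depth $M$. By
the Auslander--Buchsbaum formula they are free over the regular local rings of
$\mathcal X$. Their rank is $1$ by generic simplicity. Hence every generalized
eigenspace at $\xi^0$ is cyclic. The same argument applies to the transposed
operators, and shows that the eigenspaces are one-dimensional.
\end{proof}

\subsection{Labels}\label{ss:label}

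Prescribe an order among the $\theta_j$ of even spin and among those of odd
spin. The resulting set of parameters is convex. By Proposition \ref{simple}
the joint eigenvalues form globally defined real analytic \emph{branches} on it.

In a chamber $\theta_1<\dots<\theta_L$, use the gaps $\theta_{j+1}-\theta_j$ as
coordinates. The operators $t_m(\theta_j+u)$ extend continuously to the cube
$[0,\infty]^{L-1}$. So does each branch, because the spectrum at a boundary
point is finite and the point has arbitrarily small neighborhoods with
connected interior.

On the face where the $j$-th gap is infinite, \eqref{t} shows that the chain
splits as $\bigoplus_a\HH^{\lambda a}\otimes\HH^{a\mu}$. Each site of spin $k$
at $+\infty$ only multiplies $t_m$ by $(-1)^{\min(m,k)}$. At the corner where
all gaps are infinite, the eigenvectors are the paths, and their eigenvalues
are distinct. This labels the branches by paths. On a face at infinity, the
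branch of a path is the product of the branches of its two parts. The value at
the corner where all gaps vanish is the labeling of Theorem \ref{main}.

On each branch we choose the $p_j$ continuous, with $p_j=p_k$ whenever
$(s_j,\theta_j)=(s_k,\theta_k)$. At the infinite corner of a chamber we write
\begin{equation}\label{nu}
p_j=g(\lambda_j)-g(\lambda_{j-1})-\nu_j .
\end{equation}
The formula for a single site shows that $\nu_j\in\frac12\Z$.

\subsection{Momenta and local energy}

\begin{lemma}\label{two}
Take two sites of spins $m,k$ with $|m-k|\le1$ in the sector $(\lambda,\mu)$.
Let $\theta$ be the parameter of the site $m$ minus that of the site $k$. The
branch with middle height $a$ at $\theta=-\infty$ has middle height
$a'=a+\mathrm{sgn}(\mu-\lambda)(k-m)$ at $\theta=+\infty$. Along the way the
momentum of the site $m$ increases by
\begin{equation}\label{wind}
g(\lambda)+g(\mu)-g(a)-g(a')-\tfrac14\bigl(|\lambda-\mu|-|m-k|\bigr).
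\end{equation}
\end{lemma}

\begin{proof}
Let the dimension be $\rho+1$. We first compare neighboring branches, assuming
$\rho\ge1$. We have
$2\kappa_{1k}\check R_{1k}(u)=e^{\pi u/N}B_{1k}-e^{-\pi u/N}B_{k1}^{-1}$. So up
to scalars $t_1(u)$ is the Hermitian operator
\[
G(\theta)=e^{-\pi\theta/N}G_m+e^{\pi\theta/N}G_k ,
\]
where $G_m$ and $G_k$ are the loops of spin $1$ around $\lambda,m$ and around
$\lambda,k$. In the basis of fusion channels $J$ of $m\otimes k$, both loops
are tridiagonal with nonzero off-diagonal entries. This is the three-term
recursion of the $q$-Racah coefficients \cite{KR}.

By the Yang--Baxter equation, $G(\theta)$ preserves the kernel of
$(\kappa_{mk}\check R_{mk})(\theta+\ih)$. At $\theta=\frac i2(J+2)$ this kernel
is the sum of the channels up to $J$. So the entry $G_{J+2,J}$ vanishes there,
and hence at no real $\theta$. Thus $G(\theta)$ is a Jacobi matrix with simple
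spectrum for all real $\theta$. The branches keep their order, so $a\mapsto a'$
is increasing.

The unitary \eqref{mom} of the site $m$ is $Y=Y_0\check R_{mk}(\theta+\ih)$ with
$Y_0$ constant. By \eqref{R}, $\Delta=-iY^{-1}\partial_\theta Y$ is diagonal in
the channel basis and strictly decreasing in $J$. Let $v,v'$ be eigenvectors of
$G$ with consecutive eigenvalues $e,e'$. We claim that their $Y$-eigenvalues
differ. Otherwise the derivative of $[G,Y]=0$ gives
$\langle v',\Delta v\rangle=0$. Number the channels $0,\dots,\rho$ and sum by
parts:
\[
\langle v',\Delta v\rangle=\overline{v'_0}\,v_0\sum_{n=0}^{\rho-1}
(\Delta_n-\Delta_{n+1})\,\mathcal K_n(e,e').
\]
Here $\mathcal K_n$ is the Christoffel--Darboux kernel of $G$. By Heine's
formula, $\mathcal K_n(e,e')$ is a positive combination of the products
$\prod_{j=1}^n(e-x_j)(e'-x_j)$ over all sets of $n$ distinct eigenvalues. All
these products are nonnegative, and one is positive because $n<\rho$. This
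proves the claim.

So the phase difference between the branches $a+2$ and $a$ stays in $(0,2\pi)$.
By the formula for a single site it is $2\pi\frac{a+2}N$ at $-\infty$ and
$2\pi(1-\frac{a'+2}N)$ at $+\infty$. Since $g(a+2)-g(a)=\frac{a+2}N-\frac12$,
this proves \eqref{wind} up to a constant independent of $a$.

The determinant of $Y$ fixes the constant. It remains to check that the mean of
\eqref{wind} over $a$ equals the mean of \eqref{W} over $J$. By the reflection
$a\mapsto\ell-a$ we may assume $\delta=\mu-\lambda\ge0$, and then
$\delta\ge|m-k|$ by parity. Put
\[
P=\tfrac12|\lambda+\mu-m-k|,\qquad P'=\tfrac12|2\ell-\lambda-\mu-m-k| .
\]
Admissibility gives $a'=a+k-m$. It also shows that $\frac{a+a'}2$ runs from
$\frac\delta2+P$ to $\ell-\frac\delta2-P'$, and $J$ from $\delta$ to
$\delta+2\rho$, where $2\rho=\ell-\delta-P-P'$. Both progressions have step $2$
and variance $\rho(\rho+2)/3$. With $z=\rho-\frac\ell2$, the difference of the
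two means, multiplied by $4N$, is then
$(\delta+z)^2+z^2-\frac12\delta^2-\frac12(\delta+2z)^2=0$.
\end{proof}

Apply the lemma on the edges of the cube. For $m=k$, the symmetry
$\theta\to-\theta$ exchanges the two momenta. So their difference grows from
$0$ at $\theta=0$ to the value \eqref{wind} at $\theta=\infty$. Hence
\begin{equation}\label{nuH}
\nu_{j+1}-\nu_j=H_j\qquad\text{if }s_j=s_{j+1}.
\end{equation}
For $|m-k|=|\lambda-\mu|=1$, the lemma says that each of the two sites keeps its
value of $\nu$ when they pass each other.

In the homogeneous chain all sites have the same momentum $p$. By Lemma
\ref{omega},
\begin{equation}\label{Lp}
Lp=g(\lambda_L)-g(\lambda_0)-\sum_j\nu_j .
\end{equation}
By \eqref{nuH}, the right side is a corner transfer matrix energy. This
identity is exact for every eigenstate.

\section{TBA analysis of low-lying states}\label{sec:tba}

In this section the chain has a \emph{cluster} of $n$ sites of spin $s$ at
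$\theta=0$, with $n$ large. It also has at most two \emph{extra} sites, of spin
$s$ or $s\pm1$, at real positions. Let $\Pi$ be the sum of their momenta. Put
$X=\frac1\pi\log n$, and define $x_1$ by $ne^{-\pi x_1}=\log^3n$.

\subsection{A priori estimates}

\begin{lemma}\label{mono}
On any branch, moving the extra sites to the right increases $\Pi$ by at most
$C\log n$. Moreover
$|\partial p_j/\partial\theta_k|\le Ce^{-c_0|\theta_j-\theta_k|}$ for $j\ne k$.
\end{lemma}

\begin{proof}
We estimate derivatives where the spectrum is simple, and pass to the limit.
The derivative of an eigenvalue is a diagonal matrix element of the derivative
of the operator. This gives the second claim. It also gives
$|\partial_{\theta_j}t_m(u)|\le C$ at fixed $u$ with $\im u=\frac12$.

Let $m=s_j$. In the strip, $\log|t_m|$ is at most the bounded harmonic function
with boundary values $\frac12y_m(x)$, and the two agree at $\theta_j+\ih$. That
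harmonic function has gradient at most $C$, because $y_m$ is bounded in the
strip. So the outward normal derivative of $\log|t_m|$ at $\theta_j+\ih$ is at
least $-C$. By the Cauchy--Riemann equations, $\partial_x\arg t_m\le C$ there.

Therefore $\partial\Pi/\partial\theta_j\le C$ for each extra site. By Lemma
\ref{omega} and the second claim we also have
$|\partial\Pi/\partial\theta_j|\le Cne^{-c_0|\theta_j|}$. Integrate the smaller
of the two bounds.
\end{proof}

Call an eigenvalue \emph{low} if $|t_s(0)|\ge1-n^{-1}\log^2n$. Define $I^\pm$ by
\[
I^++I^-=-\frac n{2\pi}\log|t_s(0)|,\qquad
I^+-I^-=-\frac n{2\pi}\operatorname{Arg}\frac{t_s(\ih)}{t_s(0)} .
\]

\begin{lemma}\label{low}
For a low eigenvalue we have $I^\pm\ge-C$, and $t_s(u)=\pm1+o(1)$ in the part
$|\re u|\le x_1-1$ of the strip. For $|\re u|\le\frac X2+1$,
\begin{equation}\label{exp}
\log(\pm t_s(u))=-\frac{2\pi}n\bigl(I^+e^{\pi u}+I^-e^{-\pi u}\bigr)
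+O\bigl(n^{-3/2}e^{\pi|\re u|}\bigr).
\end{equation}
In the homogeneous chain, $nE$ is bounded above if and only if the eigenvalue
is low with $I^\pm$ bounded, and then $nE=2\pi^2(I^++I^-)+o(1)$.
\end{lemma}

\begin{proof}
Let $z$ run over the zeros of $t_s$ in the open strip. They form a finite set,
stable under conjugation. By \eqref{Tsys}, the factorization of the bounded
function $t_s$ into inner and outer parts is
\begin{equation}\label{fact}
t_s(u)=\pm\prod_z\tanh\frac{\pi(u-z)}2\cdot
\exp\int K(u-x)\log(1+y_s(x))\,dx .
\end{equation}
In the homogeneous chain this gives
\begin{equation}\label{E}
E=\sum_z\re\frac\pi{\cosh\pi z}
-\int\frac{\pi\cosh\pi x}{2\sinh^2\pi x}\log(1+y_s(x))\,dx .
\end{equation}
By \eqref{bound}, $|y_s(u)|\le C|\tanh\frac{\pi u}2|^n$ in the strip. So the
positive part of $\log(1+y_s)$ contributes $O(1/n)$ to $\log|t_s(0)|$ and to
$E$. Hence $-\log|t_s(0)|$ and $E$ are both at least $c_0\mathfrak m-C/n$, where
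\[
\mathfrak m=\sum_ze^{-\pi|\re z|}\cos(\pi\im z)
+\int e^{-\pi|x|}\,|\log(1+y_s(x))|\,dx .
\]
So $\mathfrak m\le Cn^{-1}\log^2n$ if the eigenvalue is low or if $nE$ is
bounded above.

In the rectangle $|\re u|\le x_1$, $|\im u|\le\frac14$, we have
$y_s=O(n^{-10})$. Suppose that $z$ is a zero with $|\re z|\le x_1$ and
$\im z\ge0$. Then $y_s(z-\ih)=-1$, so $\im z<\frac14$. Such a zero contributes
at least $c_0n^{-1}\log^3n$ to $\mathfrak m$, which is impossible. The part
$|x|\le x_1$ of the integrals is negligible, even for $u$ on the boundary of
the strip, since the contour can be moved inside the rectangle.

Expand the remaining terms of \eqref{fact} in $e^{\pm\pi u}$. Use
$|\cos k\phi|\le k\cos\phi$ for odd $k$ and $|\phi|\le\frac\pi2$. For
$|\re u|\le x_1-1$ we get the main term of \eqref{exp}, with coefficients
\begin{equation}\label{I}
\frac n{2\pi}\Bigl(\sum_{\pm\re z>0}2\re e^{\mp\pi z}
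-\int_{\pm x>0}e^{\mp\pi x}\log(1+y_s)\,dx\Bigr)\ge-C
\end{equation}
and with error $O(\mathfrak m\,e^{3\pi|\re u|-2\pi x_1}+n^{-9})$. Setting $u=0$
and $u=\ih$ shows that \eqref{I} equals $I^\pm+O(n^{-1/2})$. The last claim
follows by expanding \eqref{E} in the same way.
\end{proof}

\subsection{The two blocks}

\begin{lemma}\label{compact}
Take low eigenvalues with $n\to\infty$, and points $|x_n|\le\frac X2$. Along a
subsequence, $t_s(x_n+u)\to\pm1$ locally uniformly in $|\im u|<1$. For $m\ne s$,
$t_m(x_n+u)$ converges locally uniformly in $|\im u|<\frac32$ to a function
that is bounded on every narrower strip.
\end{lemma}

\begin{proof}
Put $a_m(x)=\log^+|t_m(x+i)|$, so that $a_0=a_\ell=0$. By \eqref{poly} and
\eqref{bound}, $|t_m(x+\frac{3i}2)|\le C(1+|y_m(x+i)|)$. The Poisson inequality
in $\frac12<\im u<\frac32$ gives
\[
a_m\le C+K*(a_{m-1}+a_{m+1})+K*\log|S_m|^{-1}.
\]
The extra sites contribute $O(1)$ to the last term. The cluster contributes
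only for $m=s$, and then at most $Cn(1+|x|)e^{-\pi|x|}$. For $|x|\le x_1-1$ we
have $a_s\le C$ directly, from $t_s(x+i)=(1+y_s(x+\ih))/t_s(x)$. Hence
\[
a_m\le C+K*(a_{m-1}+a_{m+1})+C\log^4n\cdot\mathbf 1_{|x|>x_1-1}.
\]
The linear operator on the right multiplies $\sin\frac{\pi m}\ell\cosh\epsilon x$
by $\cos\frac\pi\ell/\cos\frac\epsilon2$. This is less than $1$ for
$\epsilon=0$ and for $\epsilon=\frac\pi\ell$. Iterating, we find
\[
a_m(x)\le C+C\log^4n\cdot e^{\pi(|x|-x_1)/\ell}.
\]
Apply the Poisson inequality once more. For $|\re u|\le\frac34X$ it bounds $t_s$
on $|\im u|\le1$, and the other $t_m$ on closed substrips of $|\im u|<\frac32$.
Montel's theorem and Lemma \ref{low} finish the proof.
\end{proof}

In the limit $y_s=0$, so the T-system splits into two \emph{blocks}. They are
$\sigma_j=\lim t_{s+j}$ with $0\le j\le\ell'=\ell-s$, and
$\sigma_j=\lim t_{s-j}$ with $0\le j\le\ell'=s$. We change the signs of some
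$\sigma_j$ with $j\ne1$ so that $\sigma_0=1$ and the block satisfies
\eqref{Tsys} and \eqref{poly} at level $\ell'$. Its \emph{sources} are the
extra sites of spin $s+1$, respectively $s-1$, that stay at a finite distance
from $x_n$. They act as sites of spin $1$. Put $\gamma=\pi/(\ell'+2)$, and let
$\kappa$ be the function $\kappa_{11}$ of level $\ell'$.

\begin{lemma}\label{block}
\begin{enumerate}
\item[(i)] In a block without sources the $\sigma_j$ are constants. They belong
to a finite set depending only on $\ell$, and $|\sigma_1|<2$.
\item[(ii)] In a block with two sources at $\pm d$, the function
$\kappa(u-d)\kappa(u+d)\sigma_1(u)$ is a linear combination of $1$ and
$e^{\pm2\gamma u}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M\in\{0,2\}$ be the number of sources and $N'=\ell'+2$. Suppose first that
no $\sigma_j$ vanishes identically. The T-system then continues the $\sigma_j$
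meromorphically to $\C$. Define $T_j$ as in (T2), at level $\ell'$. The
T-system determines them from $T_0$ and $T_1$, so they satisfy \eqref{hier}. As
in Proposition \ref{simple}, $\psi_{j+N'}=\pm\psi_j$. Thus $T_1$ has period
$iN'$, and $T_{N'}$ is a shift of $\pm T_0$.

For $2\le r\le N'$ and $v=u+\frac{ir}2$, a Pl\"ucker relation reads
\[
T_0(v-ir+\ih)\,T_1(v)=T_{r-2}(u-\ih)T_{r-1}(u+i)-T_r(u+\ih)T_{r-3}(u).
\]
Take $-\frac12\le\im u\le0$. The arguments on the right have imaginary parts in
$[-1,1]$, and the factor $T_0$ has no zero. So $T_1$ is holomorphic and
$O(e^{M\gamma|\re v|})$ for $|\im v|\le N'/2$. Hence it is a form of degree $M$
in $e^{\pm\gamma v}$. For $M=0$ it follows that all $\sigma_j$ are constant.

If $\sigma_j\equiv0$, then $\sigma_{j\pm1}$ are constants $\pm1$, as noted
before Lemma \ref{omega}. So a block without sources breaks into pieces of the
kind just treated. On each piece the entries are, up to sign, Chebyshev
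polynomials of the first inner entry, and the last one is $\pm1$. This leaves
finitely many values for that entry, all in $(-2,2)$. This proves (i).

For (ii) we show that no $\sigma_j$ vanishes identically. Let $j$ be the
smallest index for which it does. Then $j\ge2$, because $y_1$ has zeros. The
entries above $j$ are constant by (i). By \eqref{poly}, $S_{j-1}\sigma_{j-2}$ is
constant. For $j=2$ this says that $S_1$ is constant. For $j>2$ the T-system
shows successively that $\sigma_{j-3},\dots,\sigma_1$ and $S_1$ are constant.
Both are false.
\end{proof}

These two lemmas imply the following \emph{rigidity}. Let $|x|\le\frac X2$. As
$n$ and the distance from $x$ to the extra sites in the block of $m$ tend to
infinity, $t_m$ approaches one of finitely many constants near $x$, uniformly
over low eigenvalues. So this constant cannot change when $x$ and the low
eigenvalue vary continuously, as long as the distance stays large.

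\subsection{Decoupling of left and right movers}

We now follow a branch while the extra sites move along a broken line, possibly
to or from infinity. By Rellich's theorem the eigenvalue is piecewise analytic.

\begin{proposition}\label{trans}
Fix $d\ge0$. Suppose that the initial eigenvalue is low with $I^\pm=O(\log n)$.
\begin{enumerate}
\item[(i)] Let the extra sites stay in $\theta\ge-d$, and let $\Pi$ never exceed
its initial value by more than $O(\log n)$. Then the eigenvalue stays low, and
$I^-$ and $I^+-\Pi$ change by $o(1)$.
\item[(ii)] Let them stay in $\theta\le d$, and let $\Pi$ never fall below its
initial value by more than $O(\log n)$. Then the eigenvalue stays low, and
$I^+$ and $I^-+\Pi$ change by $o(1)$.
\end{enumerate}
The errors are uniform in the branch and in the motion.
\end{proposition}

\begin{proof}
We prove (i); (ii) is its mirror image. The momentum of a site of the cluster
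is $-(I^+-I^-)/n$ modulo $\frac12$. By Lemma \ref{omega}, $I^+-I^--\Pi$ is
constant while the eigenvalue is low. So it suffices to show that $I^-$ changes
by $o(1)$ while the eigenvalue is low. For then $I^\pm=O(\log n)$, and the
eigenvalue cannot reach the boundary of the low set.

Let $x_0=-\frac X2$, and let $\mathcal C$ be the segment from $x_0-\iq$ to
$x_0+\iq$. By Lemma \ref{omega}, $\int_{\mathcal C}\Omega\,du=0$. The edges that
join $s$ to the sites of the cluster contribute $\dot\Psi$ to $\Omega$, where
\[
\Psi(u)=\frac{n\pi\log(\pm t_s(u-\iq))}{\sinh\pi(u+\iq)}
-\frac{n\pi\log(\pm t_s(u+\iq))}{\sinh\pi(u-\iq)} .
\]
By \eqref{exp}, $\int_{\mathcal C}\Psi\,du=-4\pi^2I^-+o(1)$. Remove these edges
from the graph, and let $\Omega_0$ be the sum over the others. We must show
that $\int d\tau\int_{\mathcal C}\Omega_0\,du=o(1)$. We have no bound on the
$\tau$-derivatives, so we use Stokes' theorem.

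By rigidity, each remaining $f_v$ is $f_v^0+o(1)$ near $x_0$, with $f_v^0$
independent of $\tau$, and $f_v'=o(1)$. Call $v$ \emph{degenerate} if
$f^0_v=0$. Such a vertex is inner and differs from $s$, and $y_v\to-1$. So its
neighbors are nondegenerate. For a function $f$ close to a constant $f^0\ne0$,
write $\langle f\rangle=\log(f/f^0)$.

For an ordered edge $(v,v')$ put $a=f_v(u-\iq)$ and $b=f_{v'}(u+\iq)$. Take the
one-form $\langle a\rangle\,d\log b$ if $v$ is nondegenerate, and
$-\langle b\rangle\,d\log a$ otherwise. Their sum $\eta$ satisfies
$d\eta=\Omega_0\,d\tau\wedge du$. For degenerate $v$, the coefficient of
$d\log f_v(u\pm\iq)$ in $\eta$ is $\pm\log(1-F_v(u\mp\iq))$, which is divisible
by $f_v(u\pm\iq)$. So $\eta$ is smooth, and $\int_{\mathcal C}\eta=o(1)$ for
each $\tau$.

It remains to compare the two sides $u=x_0\pm\iq$. With all functions evaluated
at $x_0$, the difference of the restrictions of $\eta$ to these sides is
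\[
\sum_{v\ \mathrm{deg.}}\log(1-F_v)\,d\log F_v
-\sum_{\substack{v\ \mathrm{inner},\\ \mathrm{nondeg.}}}
\langle1+y_v\rangle\,d\log y_v
+\sum_{\substack{(v,v'):\,v\sim v',\\ \mathrm{both\ nondeg.}}}
d\bigl(\langle f_v\rangle\langle f_{v'}^+\rangle\bigr).
\]
Here we used that the cluster factor of $y_s$ does not depend on $\tau$. Each
term of the first sum is the differential of a holomorphic function of $F_v$
near $0$. Each term of the second sum is the differential of a holomorphic
function of $y_v$ near its limit, even if that limit is $0$. So the whole
expression is the differential of a continuous function of $\tau$ that is
$o(1)$. Apply Stokes' theorem on the intervals of analyticity and add.
\end{proof}

\subsection{The ground state}

\begin{proposition}\label{gs}
For even $n$ the homogeneous chain has an eigenvalue in $\HH^{00}$ with the
following properties. It maximizes $|t_s(0)|$ over all sectors, it has
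$I^\pm\to-\frac c{24}$, and $\sigma_1=2\cos\gamma$ in both blocks.
\end{proposition}

\begin{proof}
Give the sites the parameters $\pm i\tau$ alternately, with
$0\le\tau\le\frac12$. Then $S_s\ge0$ on $\R$. The $t_m$ are holomorphic in the
closed strip and tend to $Q_m$ at both ends. Consider the set of $\tau$ for
which some eigenvalue is real and has no zero in the strip. By (T4) it contains
$\frac12$. Such an eigenvalue has $y_m\ge0$ on $\R$ and solves the TBA equation
\begin{equation}\label{TBA}
\log t_m=K*\log(1+S_mt_{m-1}t_{m+1}).
\end{equation}
So $|t_m|\ge1$ in the strip, and the set is closed.

The set is also open. A nearby eigenvalue has no zero, so it solves
\eqref{TBA}, and so does its complex conjugate. Since $\int K=\frac12$ and
$\sup y_m/(1+y_m)<1$, the right side of \eqref{TBA} is a contraction in
$(\log t_m)$ near a positive solution. So the nearby eigenvalue is real. We
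thus get a positive solution $t^{\mathrm{gs}}$ at $\tau=0$.

Any eigenvalue at $\tau=0$ satisfies
$\log|t_m|\le K*\log(1+S_m|t_{m-1}t_{m+1}|)$ on $\R$. Let
$\delta=\sup_{m,x}\log|t_m/t_m^{\mathrm{gs}}|$. If $\delta>0$, then
$\delta\le\frac12\sup\log\frac{1+e^{2\delta}y^{\mathrm{gs}}_m}{1+y^{\mathrm{gs}}_m}<\delta$,
which is absurd. This proves maximality.

The ground state is low, since $t_s(0)\ge1$. The constants of each block are
positive, so they are the numbers $Q_j$ of level $\ell'$.

Finally we use the usual dilogarithm argument \cite{KP}. Let $\mathcal L$ be the
Rogers dilogarithm and $l_m=\log(1+y_m)$. Then
\[
2\sum_m\Bigl[\mathcal L\Bigl(\frac{y_m}{1+y_m}\Bigr)\Bigr]_{X/2}^\infty
=\sum_m\int_{X/2}^\infty\bigl(l_m(\log y_m)'-l_m'\log y_m\bigr)\,dx .
\]
Insert $l_m=\log t_m^++\log t_m^-$ and \eqref{Tsys}. The terms bilinear in the
$\log t_m$ cancel in pairs after a shift of the contour by $\ih$. The vertical
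segments at $X/2$ contribute $o(1)$, by rigidity. After an integration by
parts, the terms with $\log S_s$ give
\[
2\int_{X/2}^\infty\frac{n\pi\,l_s}{\sinh\pi x}\,dx+o(1)=-8\pi^2I^++o(1),
\]
by \eqref{I}. On the left we use
$\sum_{m=1}^{\ell-1}\mathcal L(1-Q_m^{-2})=\frac{\pi^2}6(\ell-\frac{3\ell}{\ell+2})$
\cite{Ki}, at level $\ell$ for $x=\infty$ and at levels $s,\ell-s$ for
$x=X/2$. The left side tends to $\pi^2c/3$. So $I^+\to-\frac c{24}$, and
similarly for $I^-$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

Write $I^\pm(\bl)$ for the values on the homogeneous eigenvalue labeled by
$\bl$. Call a sequence of paths \emph{bounded} if these eigenvalues are low and
$I^\pm$ are bounded. By Lemma \ref{low} we must show that this is equivalent to
the boundedness of $D^\pm$, and that then $I^\pm=D^\pm-\frac c{24}+o(1)$. We may
pass to subsequences freely.

\subsection{Reduction to zigzags}

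\begin{proposition}\label{strip}
\begin{enumerate}
\item[(i)] If $\bl$ is low with $I^\pm=O(\log L)$, then
$D^++D^-\le2(I^++I^-)+C$ for large $L$.
\item[(ii)] Let $\bl$ be obtained from a zigzag $Z$ by attaching a bounded
number of steps at its ends. Then $\bl$ is bounded if and only if $Z$ is. In
that case the four numbers $I^\pm(\bl)-D^\pm(\bl)$ and $I^\pm(Z)-D^\pm(Z)$
agree up to $o(1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $I^\pm(\bl)=O(\log L)$. Shift all momenta by a common element of
$\frac12\Z$ so that $Lp=I^--I^+$. By \eqref{Lp},
\begin{equation}\label{sumnu}
\sum_j\nu_j=I^+-I^-+g(\lambda_L)-g(\lambda_0)=O(\log L).
\end{equation}
The $\nu_j\in\frac12\Z$ are nondecreasing by \eqref{nuH}. Hence
$\nu_1\le0\le\nu_L$.

Regard the last site as an extra site, and move it from $0$ to $+\infty$. Its
momentum goes from $p=o(1)$ to the value \eqref{nu}, and what remains is the
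eigenvalue of the shortened path $\bl'$. By Lemma \ref{mono}, Proposition
\ref{trans}(i) applies. It gives
\begin{equation}\label{right}
I^+(\bl')+g(\lambda_{L-1})=I^+(\bl)+g(\lambda_L)-\nu_L+o(1),\qquad
I^-(\bl')=I^-(\bl)+o(1).
\end{equation}
The momentum of the cluster stays $o(1)$, so the $\nu_j$ are correctly
normalized for $\bl'$ too. In the same way, removing the first site gives
\begin{equation}\label{left}
I^-(\bl')+g(\lambda_1)=I^-(\bl)+g(\lambda_0)+\nu_1+o(1),\qquad
I^+(\bl')=I^+(\bl)+o(1).
\end{equation}

Remove the sites with $\nu_j\ne0$ one at a time. Each removal lowers
$I^++I^-+g(\lambda_0)+g(\lambda_L)$ by $|\nu_j|-o(1)\ge\frac12|\nu_j|\ge\frac14$.
Since $I^\pm\ge-C$, the process ends after $O(\log L)$ steps, and
$\sum_j|\nu_j|\le2(I^++I^-)+C$. By \eqref{nuH}, the two sums in \eqref{D} are
$\sum_{\nu_j>0}\nu_j$ and $\sum_{\nu_j<0}|\nu_j|$. This proves (i).

For (ii), suppose that $Z$ is bounded, and normalize $\nu_j=0$ on $Z$. Attach
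the steps one at a time, bringing each new site in from infinity. Its momentum
is bounded at infinity by \eqref{nu} and \eqref{nuH}, and at $0$ by \eqref{Lp}.
By Lemma \ref{mono} it is $O(\log L)$ in between. So Proposition \ref{trans}
applies in this direction as well, and \eqref{right} and \eqref{left} hold
again. Hence $\bl$ is bounded. The converse follows by removing the steps.
Summing \eqref{right} and \eqref{left} shows that
$I^\pm(\bl)-D^\pm(\bl)=I^\pm(Z)-D^\pm(Z)+o(1)$. The two values for $Z$ are equal
by \eqref{sumnu}.
\end{proof}

\subsection{Changing the type}

It remains to compare zigzags of different types. Let $Z=(a,b,a,\dots,a)$ have
an even number $n$ of steps, with $a=r+k$ and $b=r+s-k$. For $m=s\pm1$ and
$e=\pm1$ put
\[
a'=b+e(m-s),\qquad b'=a+e,\qquad Z'=(a',b',a',\dots,a').
\]
Then $Z'$ has type $(k,r+e)$ if $m=s+1$, and $(k+e,r)$ if $m=s-1$. Assume that
this type exists. Then $(a,m,a')$ and $(b,m,b')$ are admissible.

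For a bounded zigzag put $\Gamma(Z)=I^+(Z)+g(a)=I^-(Z)+g(a)$. Let $\gamma$
belong to the block of $m$, and set
$\Phi(\alpha)=(\alpha-\frac\pi2)^2/(4\pi\gamma)$.

\begin{lemma}\label{type}
Suppose that $Z$ is bounded and that its eigenvalue has $t_m(0)\to2\cos\alpha$,
with $0<\alpha<\pi$. Put $\epsilon=i^{m+a-a'}=\pm1$. Then $Z'$ is bounded, its
eigenvalue has $|t_m(0)|\to2|\cos(\alpha+\epsilon\gamma)|$, and
\[
\Gamma(Z')-\Gamma(Z)=\Phi(\alpha+\epsilon\gamma)-\Phi(\alpha)+o(1).
\]
The two choices of $e$ give opposite signs $\epsilon$.
\end{lemma}

\begin{proof}
Add two extra sites of spin $m$ at $\theta_-\le\theta_+$, with momenta
$p_-,p_+$. Take the branch labeled by $(a,a',Z)$ when both are to the left of
the cluster. By Lemma \ref{two} its label is $(a,Z',a)$ when they are on
opposite sides, and $(Z,a',a)$ when both are to the right. By \eqref{nuH} and
the remark after it, the two sites have one common value $\nu$ in all three
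cases. The formula for a single site gives $e^{-2\pi i\nu}=\epsilon$.

Thus $\Pi=-2\nu$ when both sites are at $-\infty$ or both at $+\infty$. By Lemma
\ref{mono}, $\Pi=-2\nu+O(\log n)$ everywhere. By Proposition \ref{trans}, the
eigenvalue is low with $I^\pm=O(\log n)$ for all positions.

\emph{Step 1: the momenta in terms of $\Gamma$.}
Fix a large $d$. Keep $\theta_-=-\infty$, and move $\theta_+$ from $+\infty$ to
$d$, and then on to $-\infty$. The cluster starts as $Z'$ and ends as $Z$. On
the first leg $I^+-p_+$ is conserved up to $o(1)$, and on the second leg $I^+$
is. Initially $p_+=g(a)-g(a')-\nu$. So at $\theta_+=d$,
\[
p_+=\Gamma(Z)-\Gamma(Z')-\nu+o(1).
\]
Symmetrically, at $(\theta_-,\theta_+)=(-d,+\infty)$ we have
$p_-=\Gamma(Z')-\Gamma(Z)-\nu+o(1)$. By the second claim of Lemma \ref{mono},
\begin{equation}\label{ppm}
p_\pm=\pm\bigl(\Gamma(Z)-\Gamma(Z')\bigr)-\nu+O(e^{-c_0d})+o(1)
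\qquad\text{at }\theta_\pm=\pm d .
\end{equation}

\emph{Step 2: the momenta from the block.}
Let $\theta_\pm=\pm x$ with $0\le x\le d$, and let $\sigma_1$ be a limit of
$t_m$. Send both sites to $-\infty$, or both to $+\infty$. In either case the
cluster becomes $Z$. So $\sigma_1(\pm\infty)=2\cos\alpha$ by rigidity. By Lemma
\ref{block}(ii),
\[
\kappa(u-x)\kappa(u+x)\,\sigma_1(u)=\cos\alpha\cosh2\gamma u+\beta
\]
with $\beta$ real. Let $z$ be the value of the right side at $u=x+\ih$. Since
$|\sigma_1(x+\ih)|=1$,
\[
|z|=\sin\gamma\,|\sinh(2\gamma x+i\gamma)|,\qquad
\im z=\cos\alpha\sin\gamma\sinh2\gamma x .
\]
So $|\im z|\le|z\cos\alpha|$, and $z$ is determined by the sign $\epsilon'$ of
$\re z$. Therefore
\[
e^{2\pi ip_\pm}=\epsilon'e^{\pm i\phi(x)}+o(1),\qquad
\phi(x)=\epsilon'\arcsin\frac{\im z}{|z|}-\arg\kappa(2x+\ih),
\]
uniformly in $x\in[0,d]$. For large $n$, continuity forces $\epsilon'$ to be
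independent of $x$. At $x=0$ we have $p_+=p_-$ and $\phi=0$. So
$p_\pm=p_0\pm\phi(x)/2\pi+o(1)$, where $e^{2\pi ip_0}=\epsilon'$.

Compare this with \eqref{ppm}. We get $p_0=-\nu$, so $\epsilon'=\epsilon$.
Letting $n\to\infty$ and then $d\to\infty$, we also get
\[
\Gamma(Z)-\Gamma(Z')\to\frac{\phi(\infty)}{2\pi}
=\frac{\epsilon(\frac\pi2-\alpha)-\frac\gamma2}{2\pi}
=\Phi(\alpha)-\Phi(\alpha+\epsilon\gamma).
\]
In particular $Z'$ is bounded.

Finally, $\beta=\re z-\cos\alpha\cos\gamma\cosh2\gamma x$ is asymptotic to
$-\frac12e^{2\gamma x}\cos(\alpha+\epsilon\gamma)+o(e^{2\gamma x})$. Hence
$\sigma_1(0)\to-2\cos(\alpha+\epsilon\gamma)$ as $x\to\infty$. By rigidity this
is, up to sign, the limit of $t_m(0)$ for $Z'$. The last assertion holds
because the two values of $a'$ differ by $2$.
\end{proof}

\subsection{End of the proof}

Let $n=2\lfloor L/2\rfloor$. By Propositions \ref{gs} and \ref{strip}, the
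ground state reduces to a bounded zigzag of some type $(k_0,r_0)$. By rigidity
this zigzag has $|t_m(0)|\to2\cos\gamma$ for both $m=s\pm1$. Attaching or
removing steps does not change $\Gamma$ or $|t_m(0)|$, up to $o(1)$. So these
numbers depend only on the type.

If $0<r_0<\ell-s$, one of the two choices of $e$ in Lemma \ref{type} would give
$|t_{s+1}(0)|\to2$. This contradicts Lemma \ref{block}(i). So
$r_0\in\{0,\ell-s\}$, and similarly $k_0\in\{0,s\}$.

Now apply Lemma \ref{type} repeatedly, first in $k$ and then in $r$. By
rigidity, a step in one block leaves $|t_m(0)|$ in the other block unchanged in
the limit. We claim that after $j$ steps away from the initial value,
$|t_m(0)|\to2|\cos(j+1)\gamma|$. The first step cannot give the value $2$, so it
gives $2|\cos2\gamma|$. At each later type the two neighbors have the values
$2|\cos j\gamma|$ and $2|\cos(j+2)\gamma|$, and the previous type has the first
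of them. This proves the claim.

Up to a constant, $\Phi((j+1)\gamma)=g_{\ell'}(j)=g_{\ell'}(\ell'-j)$. Hence
zigzags of all types are bounded, and
\[
\Gamma=g_s(k)+g_{\ell-s}(r)+C_L+o(1)
\]
with $C_L$ independent of the type. A path with $D^\pm$ bounded is a zigzag
with a bounded number of steps attached. So by Proposition \ref{strip} a
sequence of paths is bounded if and only if $D^\pm$ are bounded, and then
$I^\pm=D^\pm+C_L+o(1)$.

The ground state minimizes $I^++I^-$. The minimum of $D^++D^-$ is $0$, attained
by $(0,s,0,\dots,0)$. So $C_L\to-\frac c{24}$ by Proposition \ref{gs}. This
proves Theorem \ref{main}. \qed

\subsection{Proof of Corollary \ref{torus}}

Let $L,M$ be even. Then $\mathcal Z_{L,M}$ is a sum of nonnegative terms, and
$\mathcal Z_{L,M}=\mathcal Z_{M,L}$ by the crossing symmetry of
$\check R_{ss}(0)$. The proof of Lemma \ref{low} shows that $|t_s(0)|\le e^{C/L}$
for every eigenvalue. Hence
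\[
\mathcal Z_{L+2,L+2}\le e^{2C/L}\mathcal Z_{L+2,L}
=e^{2C/L}\mathcal Z_{L,L+2}\le e^{4C/L}\mathcal Z_{L,L}.
\]
So $\mathcal Z_{L,M}$ grows at most polynomially when $M/L$ stays in a compact
subset of $(0,\infty)$.

Let $M'$ be an even integer close to $M/2$. The eigenvalues with
$|t_s(0)|\le L^{-A/L}$ contribute at most $L^{-A(M-M')/L}\mathcal Z_{L,M'}$. This
tends to $0$ if $A$ is large. The other eigenvalues are low with
$I^\pm=O(\log L)$. By Proposition \ref{strip}(i) their terms are bounded by a
constant times $e^{-\pi(D^++D^-)M/L}$, and this is summable by \eqref{1d}.
Theorem \ref{main} and dominated convergence finish the proof. \qed

\section{Example}\label{sec:ex}

Take $(s,\ell)=(1,3)$, so that $c=\frac7{10}$. Up to a doubling of the states
this is the golden chain of Fibonacci anyons \cite{FTL}. Here
$g_3(a)=a(a-3)/20$ and $g_2(1)=-\frac1{16}$. The table lists the right ends of
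the paths that minimize $D^+$, for given $r$ and final height.
\[
\begin{array}{c|cccc}
r=0&\cdots1010&\cdots0101&\cdots1012&\cdots0123\\ \hline
D^+&0&\frac1{10}&\frac35&\frac32
\end{array}
\qquad
\begin{array}{c|cc}
r=1&\cdots2121&\cdots1210\\ \hline
D^+&\frac3{80}&\frac7{16}
\end{array}
\]
These are the six conformal weights of the tricritical Ising model. The other
paths give the descendants. For instance $\cdots0101210$ has $D^+=2$, and
corresponds to $L_{-2}$ acting on the vacuum. No path with $r=0$ and final
height $0$ has $D^+=1$. So the null vector $L_{-1}|0\rangle$ is absent from the
lattice spectrum, as it should be.

\section{Discussion}\label{sec:dis}

\subsection{Summary}

The local energy of a path is a winding number of momenta in the spectral
parameter, by \eqref{nuH}. Its weighted sum is the exact momentum \eqref{Lp} of
an eigenstate. For low-lying states, Proposition \ref{trans} splits this
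momentum into the energies of right and left movers. This explains why the
one-dimensional sums of the off-critical corner transfer matrix also give the
spectrum of the critical row transfer matrix. Combined with the identities of
\cite{Be,Sc}, it shows that the Fermionic formulas count the true low-lying
eigenstates.

\subsection{Further outlook}

The theorem concerns spectra and partition functions. It does not give the
convergence of correlation functions or of the lattice Virasoro generators of
\cite{KS}. We have also not treated the following problems.
\begin{enumerate}
\item[(i)] Type $A_n^{(1)}$ with $n\ge2$, the setting of \cite{KLO}. The natural
replacement for $\mathrm{Gr}(2,N)$ is $\mathrm{Gr}(n+1,\ell+n+1)$. New
estimates are needed in place of Lemmas \ref{low} and \ref{compact}.
\item[(ii)] The Hamiltonian $-\mathbf H$, for which the $\Z_\ell$ parafermion
theory is expected \cite{BR}.
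\item[(iii)] The isotropic chains with $\ell=\infty$, where the T-system is
infinite and logarithmic corrections are expected.
\end{enumerate}

\end{document}
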